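\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\vq}{\vec{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\law}{\mathrm{law}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hit}{\mathsf{hit}}
\newcommand{\miss}{\mathsf{miss}}
\newcommand{\Patrascu}{P\u{a}tra\c{s}cu}

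\title{A Super-Logarithmic Cell-Probe Lower Bound for\\ Dynamic Nearest Neighbor Search in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that exact nearest neighbor search in a changing set of points in $\R^3$ requires $\Omega\big(\log^2 n/(\log\log n)^3\big)$ cell probes per operation. The previous lower bound in fixed dimension, from 2001, was $\Omega(\log n/\log\log n)$. Our bound is amortized from the empty set, permits error $1/3$ on each query, and holds for every polylogarithmic word size. The hard instances have integer coordinates of $O(\log^2 n)$ bits. In $\R^4$, coordinates of $O(\log n)$ bits suffice, and in $\R^5$ deletions are also unnecessary. The bound extends to bichromatic closest pairs and Euclidean minimum spanning trees in $\R^3$, convex hulls in $\R^4$, and insert-only halfplane range counting.

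The main step is a simulation theorem for queries with one-bit answers. It gives a short record of a batch of queries, conditioned on which the batch is almost independent of the memory. We build the record in $O(\log\log n)$ stages, each of which roughly halves the number of probes responsible for the dependence.
\end{abstract}

\newpage
% =====================================================================
\section{Introduction}\label{sec:intro}
% =====================================================================

We prove an unconditional $\Omega\big(\log^2 n/(\log\log n)^3\big)$ cell-probe lower bound for dynamic nearest neighbor search in three dimensions. In this problem, points are inserted and deleted, and a query asks for a stored point at minimum Euclidean distance from a given point. The bound applies to the average cost of an operation and to randomized data structures that err with probability $1/3$.

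Whether logarithmic time per operation is possible in every fixed dimension has remained unresolved. To our knowledge, the best lower bound for any fixed dimension was the $\Omega(\log n/\log\log n)$ bound of Alstrup, Husfeldt and Rauhe \cite{AHR01}. We improve it almost quadratically, and so rule out logarithmic time in every dimension $d\ge3$.

We prove the bound for the decision version, \emph{ball emptiness}: given a center and a squared radius, decide whether the closed ball contains a stored point. One nearest neighbor query answers this question.

\subsection{Previous work}\label{sec:previous}

\paragraph{Upper bounds.}
In the plane, the logarithmic method of Bentley and Saxe \cite{BS80} supports insertions and queries in $O(\log^2n)$ amortized time. Chan \cite{Cha10} obtained $O(\log^2 n)$ query time with polylogarithmic amortized time for both insertions and deletions. Without deletions, Iacono and Nekrich \cite{IN25} reduced the query time to $O(\log n)$. In three dimensions, the classical structures of near-linear size answer a query in about $\sqrt n$ time \cite{AM95}. A recent preprint \cite{MST26} computes Euclidean minimum spanning trees in $\R^3$ in near-linear time, so this offline relative of our problem gives no evidence of polynomial hardness.

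\paragraph{Lower bounds for nearest neighbor search.}
Apart from \cite{AHR01}, the cell-probe literature on proximity problems mostly concerns dimensions that grow with $n$. Examples are the static bounds of \Patrascu\ and Thorup \cite{PT09} and of Panigrahy, Talwar and Wieder \cite{PTW10}. Larsen, Malkin, Weinstein and Yeo \cite{LMWY20} proved a dynamic $\widetilde\Omega(\log^2n)$ bound in high dimension for data structures whose access pattern hides the operations.

\paragraph{Super-logarithmic dynamic lower bounds.}
Larsen \cite{Lar12} combined cell sampling with the chronogram of Fredman and Saks \cite{FS89} to prove an $\Omega((\log n/\log\log n)^2)$ bound for weighted range counting. Weinstein and Yu \cite{WY16} made it amortized. For one-bit answers, Larsen, Weinstein and Yu \cite{LWY20} reached $\widetilde\Omega(\log^{3/2}n)$. Ko reached $\Omega((\log n/\log\log n)^2)$ for multiphase Inner Product and Disjointness \cite{Ko26a,Ko26b}, and then allowed amortization and error \cite{Ko26c,Ko26d}. These multiphase proofs need the queried set to have much more entropy than the transcript of a query. A random preprocessed family of sets supplies that entropy. Ball emptiness has no such family, since the query itself specifies the range.

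\paragraph{Queries with short descriptions.}
The work closest to our simulation is Ko's tight bound for two-dimensional range parity \cite{Ko26e}. It estimates, probe by probe, the probability that a cell has changed. It covers most likely changes by a set that does not depend on the queries, lists the other likely changes, and charges visits to the covers across epochs. We use all of these ideas.

For unlikely changes, \cite{Ko26e} uses a signed estimator, and it finishes with a correlation bound for parity. That proof assumes zero error. Moreover, emptiness is a disjunction and correlates with single input bits, so it satisfies no comparable correlation bound. Our treatment of unlikely changes is different and involves no cancellation.

\paragraph{Rectangles and balls.}
The system of dyadic rectangles that we use is \Patrascu's encoding of butterfly graphs \cite{Pat11}, with one butterfly per epoch as in \cite{LWY20}. For lower bounds on $\eps$-nets, Pach and Tardos \cite{PaT13} realized such systems by halfspaces in $\R^4$, and the recent preprint \cite{Net26} treats balls in $\R^3$. We include explicit realizations with the bit lengths that we need.

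\subsection{Our results}

Our theorems hold in each of the following three settings. All coordinates are integers, and the point set is initially empty.
\begin{enumerate}[label=(\roman*)]
\item Dimension $3$, coordinates of $O(\log^2n)$ bits, insertions and deletions.
\item Dimension $4$, coordinates of $O(\log n)$ bits, insertions and deletions.
\item Dimension $5$, coordinates of $O(\log n)$ bits, insertions only.
\end{enumerate}
The word size $w$ may be large enough for a point to fit in one cell. On every fixed operation sequence, each answer must be correct with probability at least $2/3$. Section~\ref{sec:model} describes the model.

\paragraph{Total work.}
Our main theorem counts the probes of an entire sequence. Single operations may be arbitrarily slow, and queries may change the memory.

\begin{theorem}[Total work]\label{thm:total}
Let $n$ be a power of two and $\log n\le w\le(\log n)^{O(1)}$. In each of the settings (i)--(iii), there is a distribution over sequences with $n$ queries and at most $n$ updates in expectation, on which every data structure for ball emptiness has expected total cost
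\[
 \Omega\!\left(\frac{n\log^2n}{(\log\log n)^3}\right).
\]
\end{theorem}

\paragraph{Update--query trade-off.}
The query bound persists for any polylogarithmic update time, and weakens gradually beyond that.

\begin{theorem}[Trade-off]\label{thm:tradeoff}
Let $w\ge\log n$, $t_u\ge1$ and $\log(t_uw)=o(\log n/\log\log n)$. In each of the settings (i)--(iii), a data structure for ball emptiness that supports up to $n$ updates in amortized time $t_u$ has expected query time
\[
 t_q=\Omega\!\left(\frac{\log^2n}{\log^2(t_uw)\,\log\log n}\right).
\]
If $t_u$ is a worst-case bound, this holds in settings (i) and (ii) even without deletions.
\end{theorem}

These bounds are a factor $\log\log n$ below the bounds of \cite{Lar12,Ko26e} for range counting. They say nothing about planar nearest neighbor search, or about $\R^3$ with coordinates of $O(\log n)$ bits.

\paragraph{Geometric applications.}
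Corollary~\ref{cor:apps} gives the total-work bound for bichromatic closest pairs and Euclidean minimum spanning trees in $\R^3$, and for halfspace emptiness and extreme-point queries in $\R^4$. It also covers halfplane range counting in the plane under insertions alone.

\subsection{Proof overview}\label{sec:overview}

We encode dyadic rectangles, which we call \emph{boxes}, as points, and points of a square as balls. A query then asks whether a point of the square lies in a stored box. The proof turns a fast data structure into a short record of a batch of queries, and shows that such a record would reveal too much about the boxes.

\paragraph{Levels.}
There are $k$ levels of boxes, with $L$ shapes in each. The boxes of level $i$ have area $1/N_i$ and are redrawn every $N_i$ rounds, where the $N_i$ grow geometrically. As in \cite{FS89,WY16,Ko26c}, we interleave queries with updates and examine a random round. Only about $N_i$ cells, up to a polylogarithmic factor, have changed since level $i$ was last redrawn. We show that a query needs $\Omega(kL)$ probes, one for each shape up to a constant factor.

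\paragraph{The simulation.}
Fix a level and suppose that the earlier memory is known. To replay a batch of random queries, it suffices to record the changed cells that the batch reads. If each query reads few of them, this unordered set says little about each query \cite{PT09,Pat11}. The difficulty is that the record also asserts that all other cells read by the batch are \emph{unchanged}. This can correlate each query with the memory by many bits, whereas its answer has only one.

We measure the correlation by mutual information and reveal the record one probe at a time. Announcing that the batch read a changed cell adds, on average, about $\frac12\log W$ bits at most, for a polylogarithmic parameter $W$. But if the cell was thought to have changed with probability $\pi$, the announcement also \emph{removes} $\log(1/\pi)$ bits. Mutual information cannot become negative. Hence, up to a small additive term, at most half of these probes have $\pi<1/W$ (Lemma~\ref{lem:potential}). For the others, we extend the record so that they create no correlation. Repeating this $O(\log\log n)$ times makes the batch nearly independent of the memory. Each repetition lengthens the record by a factor $W$, which is the source of the extra $\log\log n$ in our bounds.

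\paragraph{The information lower bound.}
A chain rule finds a shape for which the record says little about the box containing a typical query. Several independent records then point to many boxes of this shape in which queries report an empty ball. As in \cite{Ko26c}, we apply the error guarantee input by input, so errors account for at most a third of the already rare event that such a box is present. The records therefore bias a constant fraction of the boxes towards being absent. They are too short to do so.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:dist} defines the hard sequences, Section~\ref{sec:simulation} constructs the record, and Section~\ref{sec:inner} derives the contradiction. The two theorems are deduced in Section~\ref{sec:completing} and the applications in Section~\ref{sec:apps}.

% =====================================================================
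\section{Preliminaries}\label{sec:prelim}
% =====================================================================

\paragraph{Notation.}
We write $[n]=\{1,\dots,n\}$ and take logarithms to base $2$. The prefix of length $a$ of a string $x$ is $x_{\le a}$, and $\one[\cdot]$ is the indicator of an event.

\subsection{Information theory}

We write $H$ for entropy, $I$ for mutual information and $\KL$ for relative entropy. We use the chain rule, data processing, the convexity of $\KL$, and the fact that entropy is at most the expected length of a prefix-free description. In the next two facts, $A$ and $Z$ take finitely many values.

\begin{fact}[Pinsker's inequality]\label{fact:pinsker}
If $C$ is a function of $B$, then
\[
 \E\big\|\law(A|B)-\law(A|C)\big\|_1\le\sqrt{2I(A;B|C)}.
\]
\end{fact}

\begin{fact}[Revealing a variable]\label{fact:reveal}
We have
\[
 I(A;B|C,Z)-I(A;B|C)\le H(Z|C,A)-I(Z;B|C).
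\]
If $Z$ is a function of $(A,C)$, or of $(B,C)$, then the left side is at most $0$.
\end{fact}
\begin{proof}
Expanding $I(A,Z;B|C)$ in two orders shows that the left side equals $I(Z;B|C,A)-I(Z;B|C)$. The same identity holds with $A$ and $B$ exchanged.
\end{proof}

\begin{fact}[Entropy of a rare bit]\label{fact:rare}
For every $\lambda>0$, a bit with mean $x$ has entropy at most $x\log(1/\lambda)+\lambda\log e$.
\end{fact}
\begin{proof}
The entropy is at most $x\log(e/x)$, and this concave function lies below its tangent at $\lambda$.
\end{proof}

\subsection{Cell-probe model}\label{sec:model}

The memory maps $w$-bit addresses to $w$-bit words. An operation receives its argument for free and pays only for reading and writing cells. Nothing except the memory is carried from one operation to the next. Operations may use private coins and a shared read-only random tape, all independent of the input.

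\paragraph{Error convention.}
For each fixed legal sequence and each query in it, the answer is wrong with probability at most $1/3$ over the coins.

\paragraph{Time.}
The amortized update time is $t_u$ if every fixed sequence of $j\le n$ updates costs at most $jt_u$ probes in expectation. The expected query time is $t_q$ if any one query issued after such a sequence costs at most $t_q$ probes in expectation.

% =====================================================================
\section{Main proof}\label{sec:proof}
% =====================================================================

We first reduce both theorems to a statement about a single memory state (Proposition~\ref{prop:snapshot}). Its proof has four steps. Step~1 constructs the record of a batch. Step~2 passes to one query, Step~3 selects a shape, and Step~4 obtains a contradiction from the boxes of that shape.

\subsection{The hard distribution and operation sequences}\label{sec:dist}

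\paragraph{Parameters.}
There will be $2^h$ rounds, where $h\le w$. Let $U\ge2$; it will bound the average cost of a round. Put
\begin{equation}\label{eq:params}
\begin{gathered}
 \omega=\lceil20\log(Uw)\rceil,\qquad W=2^\omega,\qquad G=\lceil10\log h\rceil,\qquad \beta=(2G+2)\omega,\\
 k=\Big\lfloor\frac h{6\omega}\Big\rfloor,\qquad L=\Big\lfloor\frac h{2\beta}\Big\rfloor,\qquad
 \theta=\frac1{200kL},\qquad T=\Big\lfloor\frac{kL}{1000}\Big\rfloor.
\end{gathered}
\end{equation}
We assume that $\beta=o(h)$ and that $h$ is sufficiently large. Then
\begin{equation}\label{eq:ranges}
 T=\Theta\!\left(\frac{h^2}{\omega^2\log h}\right),\qquad 1\le T\le h^2,\qquad \theta\ge h^{-2},\qquad \sqrt W\ge(Uw)^{10}.
\end{equation}

\paragraph{The box problem.}
A query is a pair $q=(x,y)$ of $h$-bit strings. For strings $u,v$ of lengths $a,b\le h$, the \emph{box} $B=(u,v)$ is the set of queries with $x_{\le a}=u$ and $y_{\le b}=v$. Its \emph{shape} is $(a,b)$. For $i\in[k]$ let
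\[
 d_i=\lfloor h/2\rfloor+3\omega i\le h,\qquad N_i=2^{d_i}.
\]
\emph{Level $i$} consists of the boxes of the $L$ shapes $(j\beta,d_i-j\beta)$, $j\in[L]$. The $N_i$ boxes of each such shape partition the queries. A \emph{generation} of level $i$ contains each box of the level independently with probability $\theta$.

The rounds are numbered $0,\dots,2^h-1$. At the start of every round divisible by $N_i$, an independent generation becomes the \emph{current} generation of level $i$. The generation it replaces is then called \emph{previous}, until the next replacement. A query must return
\begin{itemize}
\item $\hit$ if it lies in a box of a current generation, and
\item $\miss$ if it lies in no box of a current or previous generation.
\end{itemize}
Otherwise either answer is allowed. The error convention is that of Section~\ref{sec:model}. The query procedure is told $q$ and the round number. The work between queries may depend on the entire past at no charge.

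\paragraph{Two query schedules.}
In the \emph{interleaved} schedule, every round ends with an independent uniform query. In the \emph{single-query} schedule, the execution contains no queries, and we consider what a uniform query would do at the end of a round. In both cases the \emph{selected} query is that of an independent, uniformly random round. The expected number of boxes in all generations together is
\begin{equation}\label{eq:count}
 \sum_{i\in[k]}\frac{2^h}{N_i}\cdot LN_i\theta=\frac{2^h}{200}.
\end{equation}

\subsubsection{From boxes to balls}

For a bit string $u$, let $\tilde u=\sum_ju_j16^{-j}\in[0,1/15]$. If $|u|=a$, then
\begin{equation}\label{eq:digits}
 16^a(\tilde x-\tilde u)\in\sum_{j\le a}(x_j-u_j)16^{a-j}+[0,\tfrac1{15}].
\end{equation}
The sum is an integer and vanishes exactly when $x_{\le a}=u$. So $|16^a(\tilde x-\tilde u)|$ is at most $1/15$ if $x_{\le a}=u$, and at least $14/15$ otherwise.

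\begin{lemma}[Three dimensions]\label{lem:3d}
One can assign a point $p_B\in\R^3$ to every box and a ball to every query so that $p_B$ lies in the ball of $q$ if and only if $q\in B$. All coordinates and squared radii are integers of $O(h^2)$ bits.
\end{lemma}
\begin{proof}
Let $\eps=256^{-h-1}$ and $\hat v=\sum_jv_j\eps^{2j}$. For a box $B=(u,v)$ of shape $(a,b)$, put
\[
 \gamma=\eps^{2b+1},\qquad \sigma=256^{-a}/8,\qquad A=1+\tilde u,\qquad
 p_B=\big(\hat v-\gamma(A-\sigma),\ \gamma^2A,\ \gamma^2/2\big).
\]
Note that $\eps\le\sigma/32$. For $q=(x,y)$, put $A'=1+\tilde x$. Its ball has center $c=(\hat y,A',-A'^2)$ and squared radius $\rho^2=A'^2+A'^4$. With $\delta=(\hat y-\hat v)/\gamma-\sigma$, expanding the squares gives
\begin{equation}\label{eq:power}
 \frac{\|p_B-c\|^2-\rho^2}{\gamma^2}
 =\delta(\delta+2A)+(\tilde x-\tilde u)^2+\gamma^2\big(A^2+\tfrac14\big).
\end{equation}
As in \eqref{eq:digits}, $(\hat y-\hat v)/\eps^{2b}$ is an integer plus a number in $[0,2\eps^2]$, and the integer vanishes exactly when $y_{\le b}=v$.

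If $y_{\le b}\ne v$, then $|\delta|>3>2A$, so \eqref{eq:power} is positive. Now let $y_{\le b}=v$. Then $-\sigma\le\delta\le-\sigma/2$, so the first term on the right lies in $[-3\sigma,-\sigma/2]$. If $x_{\le a}\ne u$, the second term exceeds $6\sigma$, and \eqref{eq:power} is positive. If $x_{\le a}=u$, the second term is at most $8\sigma/225$ and the third at most $\sigma/16$, so \eqref{eq:power} is negative.

Every coordinate is an integer multiple of $\eps^{4h+3}$ and has absolute value at most $2$. Scaling by $\eps^{-4h-3}$ finishes the proof.
\end{proof}

Distinct boxes receive distinct points, since they contain different queries. In setting~(i), we replace a generation by deleting its points and then inserting the new ones. A data structure for ball emptiness thus solves the box problem. The next lemma gives the same reduction in setting~(ii). In setting~(iii), it makes old boxes expire without being deleted.

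\begin{lemma}[Four and five dimensions]\label{lem:45d}
Lemma~\ref{lem:3d} holds in $\R^4$ with integers of $O(h)$ bits. In $\R^5$, also with $O(h)$ bits, there are distinct points $p_{B,t_0}$, one for each box $B$ and round $t_0$, and a ball for each query $q$ and round $t$, with the following property. Let $B$ have level $i$ and let $t\ge t_0$. Then $p_{B,t_0}$ is inside the ball of $(q,t)$ if $q\in B$ and $t-t_0<N_i$. It is outside if $q\notin B$ or $t-t_0\ge2N_i$.
\end{lemma}
\begin{proof}
Take $\kappa=0$ in $\R^4$ and $\kappa=1$ in $\R^5$. For $B=(u,v)$ of shape $(a,b)$, define
\[
 F=256^a(\tilde x-\tilde u)^2+256^b(\tilde y-\tilde v)^2+\kappa\,\frac{t-t_0}{4\cdot2^{a+b}}-\frac38.
\]
When the point should be inside, $F\le\frac2{225}+\frac14-\frac38<-\frac19$. When it should be outside, $F\ge\frac18$. Collecting terms gives
\begin{equation}\label{eq:halfspace}
 256^{-a}F=\tilde x^2+\langle p,\chi\rangle,\qquad \chi=(1,\tilde x,\tilde y,\tilde y^2,t),
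\end{equation}
where the last coordinate is omitted if $\kappa=0$. The coefficient vector $p$ is our point. Its coordinates are multiples of $2^{-O(h)}$ and have magnitude $2^{O(h)}$. If $\kappa=1$, its last two coordinates determine $a$ and $b$, and the others then determine $u$, $v$ and $t_0$.

Choose a power of two $\Lambda=2^{O(h)}$ with $\Lambda\ge5\cdot256^h(1+\|p\|^2)$ for all these points. Use the center $c=-\Lambda\chi$ and the squared radius $\rho^2=\|c\|^2-2\Lambda\tilde x^2>0$. Then
\[
 \|p-c\|^2-\rho^2=\|p\|^2+2\Lambda\cdot256^{-a}F,
\]
which has the sign of $F$ whenever $|F|\ge1/9$. Finally scale by $2^{O(h)}$.
\end{proof}

\subsubsection{The memory at the selected query}

We isolate what the proof needs to know about a fast data structure. A \emph{snapshot} is a random variable $\bS$ that determines
\begin{itemize}
\item a memory $M$;
\item for each query $q$, a deterministic decision tree that reads at most $T$ cells and returns $\hit$ or $\miss$;
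\item for each level $i$, a set $X_i$ of boxes and a further variable $R_i$,
\end{itemize}
and that satisfies two conditions.
\begin{enumerate}[label=(S\arabic*)]
\item The set $X_i$ is distributed as a generation of level $i$ and is independent of $R_i$. The variable $R_i$ determines all the trees, and also a memory $M_i$ with
\[
 \E\big|\{\alpha:M(\alpha)\ne M_i(\alpha)\}\big|\le UN_i.
\]
\item Run the tree of a uniform query $q$, independent of $\bS$, on $M$. Then $\Pr[\miss]\ge0.65$. Moreover, for each shape of each level $i$, the box $B(q)$ of that shape containing $q$ satisfies
\[
 \Pr[\miss\text{ and }B(q)\in X_i]\le\theta/3.
\]
\end{enumerate}

\begin{proposition}\label{prop:snapshot}
No snapshot exists.
\end{proposition}

Throughout Sections~\ref{sec:simulation} and~\ref{sec:inner}, suppose that $\bS$ is a snapshot. We append to $\bS$ a sufficiently long list of independent uniform \emph{auxiliary queries}. This does not affect (S1) or (S2).

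\subsection{Step 1: a record that separates queries from memory}\label{sec:simulation}

For level $i$, put $r_i=N_i/2^\beta$. A \emph{batch} is a sequence $\vq$ of $2r_i$ independent uniform queries. Unless it is made of auxiliary queries, it is independent of $\bS$. The following theorem uses only (S1).

\begin{theorem}[Simulation theorem]\label{thm:simulation}
For some level $i$, with $N=N_i$, $r=r_i$ and $R=R_i$, there are a header $D=D(\bS)$ and a record $\Pi=\Pi(\bS,\vq)$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The header determines $R$. The record is invariant under permutations of the batch. The answer to each query of the batch is a function of $D$, $\Pi$ and that query.
\item $H(D|R)\le N/\sqrt W$ and $H(\Pi|D)\le N/W^{G+1}$.
\item $H(\Pi|\bS)\le r(4\beta T/k+1)$.
\item $I(\vq;\bS|D,\Pi)\le2rh^{-7}$.
\end{enumerate}
\end{theorem}

\subsubsection{Recording schemes}

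A \emph{probe} is a pair $\xi=(\tau,\alpha)\in[T]\times\{0,1\}^w$. A query \emph{visits} $\xi$ if its $\tau$th read, when it is run on $M$, is at address $\alpha$. As in \cite{Ko26e}, probes are ordered first by $\tau$ and then by $\alpha$.

We treat the levels in the order $1,\dots,k$. Level $i$ will produce a set $\cA_i$ of probes, determined by $\bS$ and disjoint from $\cA_1,\dots,\cA_{i-1}$, such that
\begin{equation}\label{eq:owned}
 \E|\cA_i|\le(1+GW)s_i,\qquad\text{where }s_i=TUN_i.
\end{equation}
Fix $i$, assume that the earlier sets have been constructed, and drop the subscript from $N_i,r_i,R_i,s_i$.

\paragraph{Changed probes.}
Let $K=\cA_1\cup\dots\cup\cA_{i-1}$. The initial header $D_0$ consists of $R$, the set $K$, and the word $M(\alpha)$ for each $(\tau,\alpha)\in K$. The set of \emph{changed} probes is
\[
 P=\{(\tau,\alpha)\notin K:M(\alpha)\ne M_i(\alpha)\}.
\]
Thus $\E|P|\le s$. The header $D_0$ gives a default reply to every probe: the listed word on $K$, and $M_i(\alpha)$ elsewhere. This reply is correct outside $P$.

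Let $V$ be the set of probes visited by the batch, so that $|V|\le2rT$. For $\xi=(\tau,\alpha)$, define
\[
 Y_\xi=\begin{cases}M(\alpha)&\text{if }\xi\in V\cap P,\\ \bot&\text{otherwise.}\end{cases}
\]
Any query of the batch can be replayed by using $Y_\xi$ when it is not $\bot$, and the default reply otherwise. In particular,
\begin{equation}\label{eq:causal}
 D_0,\ \vq\text{ and }(Y_{\xi'})_{\xi'<\xi}\text{ determine whether }\xi\in V.
\end{equation}

\paragraph{Schemes.}
A \emph{scheme} has a header $D$, which is a function of $\bS$ and determines $D_0$. It generates a record $\Pi=(\Pi_\xi)_\xi$ in the order of the probes. A fixed rule assigns one of three types to $\xi$, as a function of $D$ and the earlier symbols $\Pi_{<\xi}$. The next symbol is
\[
 \Pi_\xi=\begin{cases}
 (Y_\xi,\one[\xi\in V])&\text{if $\xi$ has \emph{query type},}\\
 (Y_\xi,\one[\xi\in P])&\text{if $\xi$ has \emph{memory type},}\\
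 (Y_\xi,0)&\text{if $\xi$ is \emph{open}.}
 \end{cases}
\]
The record depends on the batch only through $V$, so every scheme satisfies part~(a) of Theorem~\ref{thm:simulation}.

Let $O$ be the set of open probes in $V\cap P$, and let
\[
 \pi_\xi=\Pr[\xi\in P\mid D,\Pi_{<\xi}].
\]
The next lemma shows that only open probes can correlate the batch with the memory, and that unlikely changes reduce this correlation.

\begin{lemma}[Correlation of a scheme]\label{lem:potential}
Every scheme satisfies
\[
 I(\vq;\bS|D,\Pi)+\E\sum_{\xi\in O}\log\frac1{\pi_\xi}\ \le\ \frac\omega2\E|O|+\frac{3rT}{\sqrt W}.
\]
\end{lemma}
\begin{proof}
Initially $I(\vq;\bS|D)=0$. We reveal the symbols in order and bound the increase of the mutual information at each probe $\xi$. Condition on a value of $(D,\Pi_{<\xi})$. This fixes the type of $\xi$ and the number $\pi_\xi$. By \eqref{eq:causal}, $\one[\xi\in V]$ is now a function of $\vq$. Put $Z_\xi=\one[\xi\in V\cap P]$.

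If $\xi$ has query type, reveal $\one[\xi\in V]$, and then $Y_\xi$, which has become a function of $\bS$. If it has memory type, reveal $\one[\xi\in P]$, then $Z_\xi$, and then $Y_\xi$. At the time they are revealed, these are functions of $\bS$, of $\vq$, and of $\bS$, respectively. In both cases the revealed data are equivalent to $\Pi_\xi$. By Fact~\ref{fact:reveal}, the mutual information does not increase.

If $\xi$ is open, reveal $Z_\xi$ and then $Y_\xi$. The second step again causes no increase. The first causes an increase of at most $H(Z_\xi|\vq)-I(Z_\xi;\bS)$. Since $Z_\xi=0$ whenever $\xi\notin V$, Fact~\ref{fact:rare} with $\lambda=W^{-1/2}$ gives
\[
 H(Z_\xi|\vq)\le\frac\omega2\Pr[Z_\xi=1]+\frac{\log e}{\sqrt W}\Pr[\xi\in V].
\]
Next, $I(Z_\xi;\one[\xi\in P])$ is the expected relative entropy of $\law(\one[\xi\in P]\mid Z_\xi)$ from $\law(\one[\xi\in P])$. When $Z_\xi=1$, the event $\xi\in P$ is certain, and this relative entropy is $\log(1/\pi_\xi)$. Therefore
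\[
 I(Z_\xi;\bS)\ge I(Z_\xi;\one[\xi\in P])\ge\Pr[Z_\xi=1]\log(1/\pi_\xi).
\]
Average over the conditioning and sum over $\xi$, using $|V|\le2rT$ and $2\log e<3$.
\end{proof}

\subsubsection{Refining a scheme}

Giving memory type to all likely probes could make the record too long. Giving them all query type could reveal too much about the batch. We give query type to those that were already likely for some auxiliary batches, and memory type to the rest. The first set plays the role of the cover in \cite{Ko26e}. We obtain it by conditioning on independent records, in the manner of correlation rounding \cite{RT12}.

\begin{lemma}[Halving]\label{lem:halving}
Given a scheme $(D,\Pi)$ and an integer $\nu\ge1$, there are a scheme $(D',\Pi')$ and a set $\cC$ of probes, determined by $D'$ and disjoint from $K$, with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item $D'$ determines $D$, and $H(D'|D)\le\nu H(\Pi|D)$.
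\item Only open probes change type. Those that acquire query type lie in $\cC$, and $\E|\cC|\le Ws$.
\item In expectation, at most $s/\nu$ probes of $P$ acquire memory type.
\item The set $O'$ of the new scheme satisfies $\omega\E|O'|\le\frac\omega2\E|O|+3rT/\sqrt W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Form $\nu$ batches from auxiliary queries that have not been used before. Let $\Pi^1,\dots,\Pi^\nu$ be their records in the given scheme, and put
\[
 \cL^j=\big\{\xi:\Pr[\xi\in P\mid D,\Pi^1,\dots,\Pi^{j-1},\Pi^j_{<\xi}]\ge1/W\big\},\qquad
 \cL^j_{\mathrm{new}}=\cL^j\setminus\bigcup_{j'<j}\cL^{j'}.
\]
These sets avoid $K$, because $D$ determines $K$ and $P\cap K=\emptyset$. The event $\xi\in\cL^j_{\mathrm{new}}$ is determined by the variables in the displayed conditioning. Hence
\[
 \Pr[\xi\in\cL^j_{\mathrm{new}}]\le W\Pr[\xi\in\cL^j_{\mathrm{new}}\cap P].
\]
The sets $\cL^j_{\mathrm{new}}$ are disjoint. Summing over $\xi$ and $j$ therefore gives $\E|\bigcup_j\cL^j|\le Ws$. Disjointness also gives an index $j$ with $\E|\cL^j_{\mathrm{new}}\cap P|\le s/\nu$. Fix this index and define
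\[
 D'=(D,\Pi^1,\dots,\Pi^{j-1}),\qquad \cC=\cL^1\cup\dots\cup\cL^{j-1}.
\]
Subadditivity of entropy gives (1).

For the actual batch, let $\pi'_\xi=\Pr[\xi\in P\mid D',\Pi_{<\xi}]$, where $\Pi$ is still the old record. A probe that was not open keeps its type. A probe that was open acquires query type if it lies in $\cC$. Otherwise it acquires memory type if $\pi'_\xi\ge1/W$, and stays open if $\pi'_\xi<1/W$. By induction on $\xi$, the pair $(D',\Pi'_{<\xi})$ determines $\Pi_{<\xi}$, and hence the old and new types of $\xi$. So this rule defines a scheme, and (2) holds.

The triples $(P,D',\Pi)$ and $(P,D',\Pi^j)$ have the same distribution. The choice of $j$ thus gives (3). Finally, the old rule together with the longer header $D'$ is also a scheme. Apply Lemma~\ref{lem:potential} to it. Its mutual information is nonnegative, $O'\subseteq O$, and $\log(1/\pi'_\xi)>\omega$ for all $\xi\in O'$. This gives (4).
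\end{proof}

\subsubsection{Completing the simulation theorem}

\begin{proof}[Proof of Theorem~\ref{thm:simulation}]
Start with the header $D_0$ and with every probe open. Put $\nu_g=W^{2G+1-g}$, and apply Lemma~\ref{lem:halving} with $\nu=\nu_g$ for $g=0,\dots,G-1$. Write $D_g$, $\Pi^{(g)}$ and $O_g$ for the objects after $g$ applications, and let $(D,\Pi)=(D_G,\Pi^{(G)})$. Let $\cA_i$ be the union of $P$ and the $G$ sets $\cC$. It avoids $K$ and satisfies \eqref{eq:owned}, so the construction can proceed to the next level.

\emph{Lengths.}
A list of $j$ probes, each with a word or a record symbol, has a prefix-free description of at most $3wj+1$ bits. Since $s_{i-1}=s/W^3$, \eqref{eq:owned} gives $\E|K|\le2(1+GW)s/W^3\le s/W$. Thus $H(D_0|R)\le7ws/W$.

A record symbol differs from $(\bot,0)$ only at a visited probe or at a probe of $P$ with memory type. We have $2rT=2TN/W^{2G+2}\le s/\nu_{-1}$. By part (3) of Lemma~\ref{lem:halving}, the expected number of such symbols in $\Pi^{(g)}$ is at most
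\[
 \sum_{g'=-1}^{g-1}\frac s{\nu_{g'}}\le\frac{2s}{W\nu_g}.
\]
The right side is at least $1$, so $H(\Pi^{(g)}|D_g)\le7ws/(W\nu_g)$. By part (1), each application adds at most $7ws/W$ to the entropy of the header. Using $s\le w^2UN$, $G+1\le w$ and \eqref{eq:ranges}, we obtain
\[
 H(D|R)\le\frac{7(G+1)ws}W\le\frac N{\sqrt W},\qquad
 H(\Pi|D)\le\frac{7ws}{W^{G+2}}\le\frac N{W^{G+1}}.
\]
This is (b).

\emph{Correlation.}
Since $|O_0|\le2rT$, part (4) gives $\omega\E|O_G|\le2rT\omega2^{-G}+6rT/\sqrt W$. By Lemma~\ref{lem:potential},
\[
 I(\vq;\bS|D,\Pi)\le rT\big(\omega2^{-G}+6/\sqrt W\big)\le2rh^{-7},
\]
where we used $T\le h^2$, $\omega\le h$ and $2^G\ge h^{10}$. This is (d).

\emph{Choice of the level.}
Parts (a), (b) and (d) hold at every level. The sets $\cA_1,\dots,\cA_k$ are disjoint, and a query visits at most $T$ probes. So for some $i$, a uniform query independent of $\bS$ visits at most $T/k$ probes of $\cA_i$ in expectation. At this level, $\E|V\cap\cA_i|\le2rT/k$.

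The set $\cA_i$ contains $P$ and every probe of query type. Therefore $\bS$ and $V\cap\cA_i$ determine $\Pi$. Apply Fact~\ref{fact:rare} with $\lambda=2^{-2\beta}$ to the bits $\one[\xi\in V]$, $\xi\in\cA_i$, conditioned on $\bS$. As $\E|\cA_i|\le W^2N$, we get
\[
 H(\Pi|\bS)\le2\beta\E|V\cap\cA_i|+2^{-2\beta}W^2N\log e\le r(4\beta T/k+1).
\]
This is (c).
\end{proof}

\subsection{Information lower bound (Steps 2--4)}\label{sec:inner}

Fix the level, header and record of Theorem~\ref{thm:simulation}, and write $d=d_i$.

\subsubsection{Step 2: a single query}

By the chain rule,
\[
 \sum_{j=1}^rI(q_j;\Pi|\bS,q_{<j})\le H(\Pi|\bS),\qquad
 \sum_{j=1}^rI(q_j;\bS|D,\Pi,q_{<j})\le I(\vq;\bS|D,\Pi).
\]
By Markov's inequality, there is an index $\iota\in[r]$ at which both terms are at most three times their respective averages. Put $q=q_\iota$ and $Z=(\Pi,q_{<\iota})$. The query $q$ is uniform and independent of $(\bS,q_{<\iota})$, and $q_{<\iota}$ has at most $2hr\le N/W^{G+1}$ bits. Hence
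\begin{equation}\label{eq:single}
 H(Z|D)\le\frac{2N}{W^{G+1}},\qquad
 I(q;Z|\bS)\le\frac{12\beta T}k+3,\qquad
 I(q;\bS|D,Z)\le6h^{-7}.
\end{equation}
The answer to $q$ is a function of $(D,Z,q)$.

\subsubsection{Step 3: a shape about which little is revealed}

Put $m=W^G$, so that $\log m=G\omega\ge\beta/3$.

\begin{claim}\label{clm:shape}
For some shape of level $i$, the box $B(q)$ of that shape containing $q$ satisfies
\[
 I(B(q);Z|\bS)+1\le\tfrac1{20}\log m.
\]
\end{claim}
\begin{proof}
Write $q=(x,y)$. For $j\in[L]$, let $x^{[j]}$ be the $j$th block of $\beta$ bits of $x$, and put
\[
 B_j=(x_{\le j\beta},\,y_{\le d-j\beta}),\qquad B_j'=(x_{\le(j-1)\beta},\,y_{\le d-j\beta}).
\]
Thus $B_j$ is the box of the $j$th shape containing $q$, and it is equivalent to the pair $(B'_j,x^{[j]})$. The coarser box $B'_j$ is uniform on a set of $2^{d-\beta}=r$ values.

We first show that $I(B_j';Z|\bS)\le1$. Let $\hat\mu$ be the empirical distribution of the coarser boxes of $q_\iota,\dots,q_{2r}$. There are $r'>r$ of these queries. Because the record is symmetric, they are exchangeable given $(\bS,Z)$. So $\law(B'_j|\bS,Z)=\E[\hat\mu|\bS,Z]$. Convexity of relative entropy and Jensen's inequality give
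\[
 I(B_j';Z|\bS)\le\E\KL(\hat\mu\,\|\,\mathrm{uniform})
 \le\log\E\Big[r\sum_{B'}\hat\mu(B')^2\Big]=\log\Big(1+\frac{r-1}{r'}\Big)\le1.
\]

The block $x^{[j]}$ is uniform and independent of $(\bS,y,x_{\le(j-1)\beta})$, and this triple determines $B_j'$. Since conditioning cannot increase entropy,
\[
 I(x^{[j]};Z|\bS,B_j')\le I(x^{[j]};Z|\bS,y,x_{\le(j-1)\beta}).
\]
By the chain rule, the right sides sum to at most $I(q;Z|\bS)$. Consequently
$\sum_jI(B_j;Z|\bS)\le L+I(q;Z|\bS)$.
By \eqref{eq:single} and $T\le kL/1000$, some $j$ has
\[
 I(B_j;Z|\bS)+1\le5+\frac{12\beta}{1000}\le\frac\beta{60}\le\frac{\log m}{20}.\qedhere
\]
\end{proof}

\subsubsection{Step 4: a corruption bound}

\begin{proof}[Proof of Proposition~\ref{prop:snapshot}]
Fix the shape of Claim~\ref{clm:shape}. For functions on its $N$ boxes, write $\langle f,f'\rangle=\frac1N\sum_Bf(B)f'(B)$. Let $X(B)=\one[B\in X_i]$, and define
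\begin{align*}
 \varphi(B)&=N\Pr[B(q)=B,\ \miss\mid D,Z],\\
 \psi(B)&=N\Pr[B(q)=B,\ \miss\mid\bS,Z],\\
 \mu(B)&=N\Pr[B(q)=B\mid\bS,Z].
\end{align*}
Then $0\le\psi\le\mu$ and $\E[\mu(B)|\bS]=1$. Condition (S2) says that
\begin{equation}\label{eq:psi}
 \E\langle\psi,1\rangle\ge0.65,\qquad \E\langle\psi,X\rangle\le\theta/3.
\end{equation}
Since the answer is a function of $(D,Z,q)$, Fact~\ref{fact:pinsker} and \eqref{eq:single} give
\begin{equation}\label{eq:eta}
 \eta:=\E\langle|\varphi-\psi|,1\rangle\le\sqrt{12h^{-7}}=o(\theta).
\end{equation}

\emph{Discarding large values.}
We have $\E\log\mu(B(q))=I(B(q);Z|\bS)$. The negative part of $\log\mu(B(q))$ has expectation less than $1$, because $z\log(1/z)<1$ on $(0,1]$. Markov's inequality and Claim~\ref{clm:shape} give $\Pr[\mu(B(q))>\sqrt m]\le0.1$. So $\psi'=\psi\cdot\one[\mu\le\sqrt m]$ satisfies
\[
 \E\langle\psi',1\rangle\ge0.55,\qquad \E[\psi'(B)|\bS]\le1,\qquad \E[\psi'(B)^2|\bS]\le\sqrt m.
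\]

\emph{Averaging records.}
Draw $Z_1,\dots,Z_m$ independently from $\law(Z|\bS)$. Let $\bar\varphi$, $\bar\psi$ and $\bar\psi'$ be the averages of the corresponding $m$ functions. Put
\[
 f=\min\{1,\bar\varphi\},\qquad C=(D,Z_1,\dots,Z_m).
\]
The function $f$ takes values in $[0,1]$ and is determined by $C$. By \eqref{eq:psi} and \eqref{eq:eta},
$\E\langle f,X\rangle\le\theta/3+\eta$.
In the other direction, $\E[\psi'|\bS]\le1$ implies the pointwise bound
\[
 \min\{1,\bar\psi\}\ge\min\{1,\bar\psi'\}\ge\bar\psi'-\big|\bar\psi'-\E[\psi'|\bS]\big|.
\]
At each box, the conditional variance of $\bar\psi'$ is at most $m^{-1/2}$, so the last term has expectation at most $m^{-1/4}$. Thus $\E\langle f,1\rangle\ge0.55-m^{-1/4}-\eta$. For large $h$, the two estimates give
\begin{equation}\label{eq:bias}
 \E\langle f,\theta-X\rangle\ge\theta\big(0.55-m^{-1/4}-\eta\big)-\theta/3-\eta\ge\theta/5.
\end{equation}

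\emph{The records are too short.}
The bits $X(B)$ are independent of each other and of $R$, and each has mean $\theta$. By Theorem~\ref{thm:simulation}(b) and \eqref{eq:single},
\[
 \sum_BI(X(B);C)\le I(X;C)\le H(C|R)\le H(D|R)+mH(Z|D)\le\frac{2N}{\sqrt W}.
\]
Fact~\ref{fact:pinsker} and the concavity of the square root now yield
\[
 \E\langle f,\theta-X\rangle\le\frac1N\sum_B\E\big|\theta-\E[X(B)|C]\big|
 \le\frac1N\sum_B\sqrt{I(X(B);C)/2}\le W^{-1/4}\le h^{-5}.
\]
This contradicts \eqref{eq:bias}, since $\theta\ge h^{-2}$.
\end{proof}

\subsection{Completing the dynamic bounds}\label{sec:completing}

\begin{lemma}[Lower bound for boxes]\label{lem:boxes}
Consider a data structure for the box problem, under either query schedule. If the $2^h$ rounds cost at most $U2^h$ probes in expectation, then the selected query costs more than $T/100$ probes in expectation.
\end{lemma}
\begin{proof}
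Suppose not. We construct a snapshot, contradicting Proposition~\ref{prop:snapshot}. Let $\bS$ consist of the selected round $t$, all generations, the queries of earlier rounds if there are any, and all coins. The query of each round has its own private coins. Let $M$ be the memory just before the selected query. For each $q$, obtain a tree by running the query procedure with its coins and keeping its writes in local storage. If it attempts more than $T$ reads, stop and return $\hit$.

Let $X_i$ be the current generation of level $i$ in round $t$, and let $R_i$ be all of $\bS$ except $X_i$. These are independent, and $R_i$ determines the trees. Divide the rounds into consecutive blocks of length $N_i$. Let $M_i$ be the memory just before the block containing $t$. It is determined by $R_i$. Every cell on which $M$ and $M_i$ differ was written during that block. The block is uniformly random and independent of the execution, so its expected cost is at most $UN_i$. This proves (S1).

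A uniform query lies in a box of a current or previous generation with probability at most $2kL\theta=0.01$. By Markov's inequality, it is stopped with probability at most $0.01$. Hence $\Pr[\miss]\ge0.99\cdot\frac23-0.01=0.65$. For a fixed shape of level $i$, the event $B(q)\in X_i$ has probability $\theta$ and does not involve the coins. On every input in this event, $\miss$ is a wrong answer, and so has probability at most $1/3$. This proves (S2).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:total} and~\ref{thm:tradeoff}]
By Lemmas~\ref{lem:3d} and~\ref{lem:45d}, a data structure for ball emptiness solves the box problem in each setting. It uses one ball query per query, and at most one insertion and one deletion per box of a generation. By \eqref{eq:count}, the expected number of updates is at most $2^h/100$.

\emph{Total work.}
Take $h=\log n$, $U=h^2$ and the interleaved schedule. This distribution does not depend on the data structure. Here $\omega=\Theta(\log\log n)$, so $T=\Theta(\log^2n/(\log\log n)^3)$. If the expected total cost were at most $nT/100\le U2^h$, the selected query would cost at most $T/100$ in expectation. Lemma~\ref{lem:boxes} excludes this.

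\emph{Update--query trade-off.}
Take $h=\lfloor\frac12\log n\rfloor$, $U=2t_u$ and the single-query schedule. The hypothesis on $t_uw$ gives $\beta=o(h)$. There are never more than $2kL2^h\le n$ updates, and their expected cost is at most $U2^h$. Lemma~\ref{lem:boxes} gives $t_q>T/100$, which is the claimed bound by \eqref{eq:ranges}.

For worst-case insertion time, execute round $0$ only, and insert its generations in the order $X_k,\dots,X_1$. No deletion occurs. Define the snapshot as in Lemma~\ref{lem:boxes}, but with $t=0$ and with $M_i$ the memory just before $X_i$ is inserted. The expected number of later writes is at most $t_u\sum_{j\le i}L\theta N_j\le UN_i$. So (S1) holds. If $t_q\le T/100$, then (S2) holds as before, contradicting Proposition~\ref{prop:snapshot}.
\end{proof}

% =====================================================================
\section{Geometric applications}\label{sec:apps}
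% =====================================================================

Lemma~\ref{lem:boxes} applies to any problem that can simulate the box problem. We give three groups of examples, with the error convention of Section~\ref{sec:model}.

\begin{corollary}[Total work for geometric problems]\label{cor:apps}
Let $n$ and $w$ be as in Theorem~\ref{thm:total}. Each problem below has a distribution over sequences of expected length $O(n)$, starting from the empty set, on which every data structure has expected total cost $\Omega\big(n\log^2n/(\log\log n)^3\big)$.
\begin{enumerate}[label=(\alph*)]
\item \emph{Closest pairs and spanning trees in $\R^3$:} insert and delete points with $O(\log^2n)$-bit coordinates, and report a closest red--blue pair. The same holds for reporting a longest edge of a Euclidean minimum spanning tree.
\item \emph{Convex hulls in $\R^4$:} insert and delete points with $O(\log n)$-bit coordinates, and test whether a halfspace is empty. The same holds for reporting an extreme point in a given direction.
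\item \emph{Halfplane range counting:} insert planar points with $O(\log n)$-bit coordinates, and count the points in a halfplane.
\end{enumerate}
\end{corollary}

\begin{proof}
We simulate the interleaved box problem with $O(1)$ operations per query and per box. The proof of Theorem~\ref{thm:total} then applies unchanged.

\paragraph{Closest pairs and spanning trees.}
Color the points of Lemma~\ref{lem:3d} red. To answer a query, insert the center $c$ of its ball as the only blue point, ask for the closest pair, and delete $c$. The interleaved schedule permits these writes during a query.

Before scaling, all coordinates of the points $p_B$ have absolute value at most $2\eps$, while the second coordinate of $c$ is at least $1$. Every edge at $c$ is therefore longer than every other edge. So a longest edge of a minimum spanning tree joins $c$ to a nearest neighbor. In either problem, return $\miss$ if there is no pair to report.

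\paragraph{Convex hulls.}
By \eqref{eq:halfspace} with $\kappa=0$, we have $q\in B$ exactly when $p_B$ lies in the halfspace $\tilde x^2+\langle p,\chi\rangle\le0$. An extreme point in direction $-\chi$ decides whether this halfspace is empty.

\paragraph{Halfplane range counting.}
For $B=(u,v)$ of shape $(a,b)$, put
\[
 \ell_B(q)=16^a(\tilde x-\tilde u)+2\cdot16^b(\tilde y-\tilde v).
\]
By \eqref{eq:digits}, this is an integer plus a number in $[0,1/5]$. The integer has signed base-$16$ digits of the form $\delta_1+2\delta_2$, with $\delta_1,\delta_2\in\{-1,0,1\}$. It vanishes exactly when all these differences vanish, that is, when $q\in B$. Hence, for every $\zeta\in[1/4,3/4]$,
\[
 \one[q\in B]=\one[\ell_B(q)\le\zeta]-\one[\ell_B(q)\le-\zeta].
\]
Define the planar point $p(B,\zeta)=(p_1,p_2)$ by $p_1=2\cdot16^{b-a}$ and $p_2=\tilde u+p_1\tilde v+16^{-a}\zeta$. Then $\ell_B(q)\le\zeta$ says that $p(B,\zeta)$ lies in the halfplane $p_2\ge\tilde x+\tilde yp_1$, which depends only on $q$.

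Keep two point sets, called positive and negative. To add $B$, insert $p(B,\zeta)$ into the positive set and $p(B,-\zeta)$ into the negative set. To remove $B$, do the opposite. The difference of the two counts is the number of current boxes containing $q$. Each time, choose $\zeta$ to be a multiple of $2^{-3h}$ for which both points are new. After scaling, all coordinates are integers of $O(h)$ bits.

For each set, take the majority answer of a constant number of independent copies of the data structure. Both counts are then correct with probability at least $2/3$. The copies fit in one memory of word size $w+O(1)$, which is the word size we use in \eqref{eq:params}. The hard distribution is the operation sequence of one of the two sets, chosen uniformly at random.
\end{proof}

\section*{AI methodology}
The results and text of this paper were produced by an AI system (Claude). The proofs have not been refereed or formally verified.

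\end{document}
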